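\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Rem}[Th]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\les}{\lesssim}
\newcommand{\lea}{\lessapprox}
\newcommand{\ep}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\om}{\omega}
\newcommand{\vt}{\vartheta}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
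\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Smooth blow up for the Zakharov system]{Finite time blow up for the energy critical\\ Zakharov system: smooth data and a universal rate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct radial solutions of the 4D Zakharov system with $C_c^\infty$ data which blow up at a finite time $T$ by concentrating the ground state $(e^{i\theta}\lambda W(\lambda x),\lambda^2W^2(\lambda x))$ at the rate
\[
\lambda(t)=\big(2\sqrt3+o(1)\big)\frac{\sqrt{|\log(T-t)|}\;\log|\log(T-t)|}{T-t}.
\]
The remainder converges in the energy space as $t\to T$. The regime is stable in codimension one, in a topological sense. No spectral or numerical assumption is used.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Zakharov system \cite{Z} couples the envelope $\psi$ of a Langmuir wave to the real ion density $n$. We study it in four space dimensions,
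\begin{equation}\label{Zak}
\begin{cases}
\;i\partial_t\psi+\Delta\psi=-n\psi&\text{in }[0,T)\times\R^4,\\
\;\Box n=\Delta(|\psi|^2)&\text{in }[0,T)\times\R^4,
\end{cases}
\qquad \Box=-\partial_t^2+\Delta .
\end{equation}
With the velocity $v=\nabla(-\Delta)^{-1}\partial_tn$, the second line reads $\partial_tn=-\dv v$, $\partial_tv=-\nabla(n-|\psi|^2)$. The mass $\|\psi\|_{L^2}^2$ and the energy
\[
E=\int|\nabla\psi|^2-n|\psi|^2+\tfrac12n^2+\tfrac12|v|^2
\]
are conserved. Although \eqref{Zak} has no scaling symmetry, it has the stationary solutions
\[
(e^{i\theta}W_\lambda,W_\lambda^2),\qquad W_\lambda(x)=\lambda W(\lambda x),\qquad W(x)=\big(1+|x|^2/8\big)^{-1}.
\]

In dimension two, blow up solutions go back to Glangetas--Merle \cite{GM}, and their stability is studied by Ghoul--Liu--Masmoudi \cite{GLM}. For recent blow up results in dimensions two and three see Yin \cite{Yin} and Liu \cite{Liu}.

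\subsection{The energy-critical Zakharov system}
The sharp local theory in dimension four is due to Candy--Herr--Nakanishi \cite{CHN1}. We only need two facts. The system is locally wellposed for $(\psi,n,\partial_tn)\in H^2\times H^1\times L^2$, with a time of existence bounded below in terms of the norm \cite{GTV}. Higher Sobolev regularity of the data persists as long as this solution exists \cite[Section 5]{BGHN}, \cite[Section 8]{CHN1}. For global existence and scattering below the ground state we refer to \cite{GN,CHN2,CN}.

The work closest to ours is that of Krieger--Schmid. In \cite{KS1}, building on \cite{KST,Per}, they construct approximate solutions of arbitrary order which concentrate $W$ at the rate $\lambda(t)=(T-t)^{-1/2-\nu}$, for large irrational $\nu$. These have only finite regularity, of order about $2\nu$. In \cite{KS2} they correct them to exact solutions, subject to numerical non-degeneracy assumptions. The construction starts from the blow up time. It does not decide whether the ground state can collapse from smooth data, and it gives no stability.

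\medskip
\noindent\textbf{Our result.} Let $\cX$ be the space of radial data $(\psi_0,n_0,n_1)$ for $(\psi,n,\partial_tn)$ with norm
\[
\|\psi_0\|_{H^2}+\|n_0\|_{L^2}+\|\la x\ra\nabla n_0\|_{L^2}+\|\la x\ra n_1\|_{L^2}.
\]

\begin{Th}\label{main}
Let $\delta_0>0$. There are a continuous arc $\mathcal C_0:[-1,1]\to\cX$ and $\epsilon_0>0$ with the following property. Every continuous arc $\mathcal C:[-1,1]\to\cX$ of Schwartz data with $\sup\|\mathcal C-\mathcal C_0\|_{\cX}<\epsilon_0$ contains a point whose solution of \eqref{Zak} lies in $H^\infty$ on $[0,T)$ and blows up at a time $T<\infty$. For this solution there are continuous functions $\lambda(t)>0$, $\theta(t)\in\R$ and $(\psi^*,n^*,v^*)\in H^1\times L^2\times L^2$ such that
\[
\big(\psi-e^{i\theta}W_{\lambda},\;n-W_\lambda^2,\;v\big)(t)\longrightarrow(\psi^*,n^*,v^*)\quad\text{in }\dot H^1\times L^2\times L^2\text{ as }t\to T,
\]
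the norm of the left side is less than $\delta_0$ on $[0,T)$, and
\begin{equation}\label{rate}
\lambda(t)=\big(2\sqrt3+o(1)\big)\frac{\sqrt{|\log(T-t)|}\;\log|\log(T-t)|}{T-t}.
\end{equation}
In particular there are such solutions with data in $C_c^\infty(\R^4)$.
\end{Th}

\begin{Rem}
In comparison with \cite[Theorem 1.1]{KS1} and \cite{KS2}, the solutions are exact and smooth, the result is unconditional, and it persists under perturbation of the data. The rate is a different one: \eqref{rate} is a logarithmic correction to the exponent $\nu=\frac12$, and its constant does not depend on the data. The concentration speed $\frac{d}{dt}\lambda^{-1}$ tends to zero only logarithmically.
\end{Rem}

\begin{Rem}
Stability in codimension one is meant in the sense of the theorem. We do not prove that the blow up data form a manifold, and we do not treat non-radial perturbations. We make no claim about the behaviour of $\theta(t)$.
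\end{Rem}

\subsection{Outline of the paper and notation}
\emph{Outline.} Put $\ell=1/\lambda$. Near the soliton, $\psi$ evolves on the time scale $\ell^2$ and $n$ on the much longer scale $\ell$. As a result, $-\Delta-n$ is forced to keep a zero energy resonance $P$, and $|\psi|^2$ stays close to a multiple of $P^2$. Section \ref{sec:res} studies this constraint, and Section \ref{sec:set} sets up a bootstrap. Section \ref{sec:schr} shows that the constraint holds up to a power of $\ell$, provided one unstable quantity is controlled. Section \ref{sec:wave} treats the constrained wave equation by a single energy estimate. Section \ref{sec:final} contains the shooting argument, the derivation of \eqref{rate} and the convergence of the remainder.

The general scheme, with a corrected profile, a higher order energy and a flux computation, is that of Rodnianski--Sterbenz \cite{RS} and Rapha\"el--Rodnianski \cite{RR}. It was combined with shooting by Hillairet--Rapha\"el \cite{HR} for the 4D wave equation, and recently by Kim \cite{Kim} for the 3D NLS. The functional in Lemma \ref{lem:energy} is a modulated energy in the spirit of \cite{Br}, and the identity behind Lemma \ref{lem:ext} is a form of the pseudo-conformal law \cite{GV}.

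\smallskip
\emph{Notation.} All functions are radial and $r=|x|$. We normalize the measure by $\int f=\frac3{16}\int_0^\infty f\,r^3dr$, so that $\int W^4=\int|\nabla W|^2=1$. We write $\|\cdot\|$ for the $L^2$ norm, $\la f,g\ra=\re\int\bar fg$, and a dot for $\partial_t$. The cut-off $\chi$ is smooth, equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$. For a ball, a dyadic annulus or a union of such sets $\Omega$ we put $\|f\|_{\dot H^1(\Omega)}=\||f_r|+|f|/r\|_{L^2(\Omega)}$. Hardy's inequality and the bound $\|f\|_{L^4(\Omega)}+\|rf\|_{L^\infty(\Omega)}\les\|f\|_{\dot H^1(\Omega)}$ are used freely.

\section{The resonance constraint}\label{sec:res}

\subsection{The linearized operator}
Let $D=2+r\partial_r$ and $\cL=-\Delta-W^2$. The operator $D$ is skew on $L^2$, and $\la\nabla f,\nabla Df\ra=\|\nabla f\|^2$. We have
\begin{equation}\label{alg}
\begin{gathered}
\int W^k=\frac{6}{(k-1)(k-2)}\quad(k\ge3),\qquad DW^k=2kW^{k+1}-2(k-1)W^k,\\
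8\Delta W^k=4k(k-1)W^{k+1}-4k(k+1)W^{k+2}.
\end{gathered}
\end{equation}
Let $e_k=W^2\varphi_k(2W-1)$, $k\ge0$, where $\varphi_k$ is the Gegenbauer polynomial of degree $k$ for the weight $1-x^2$, with positive leading coefficient and $\|e_k\|=1$. These functions come from the zonal harmonics of $\mathbb S^4$ and form an orthonormal basis of $L^2_{rad}$, with $e_0=W^2$. The eigenvalue equation (cf.\ \cite{BE}) and the three term recursion give
\begin{equation}\label{basis}
\cL\frac{e_k}W=\frac{k(k+3)}2We_k,\qquad De_k=d_ke_{k+1}-d_{k-1}e_{k-1},\qquad d_k^2=\frac{(k+2)^2(k+1)(k+3)}{(2k+3)(2k+5)}.
\end{equation}
Here $d_k>0$ for $k\geq0$ and $d_{-1}=0$. Let $\Pi$ be the $L^2$ projection onto $\{e_0,e_1\}^\perp$, and set
\[
Kf=2W\cL^{-1}(W\Pi f),\qquad A=\Pi-K,\qquad B=[D,A],
\]
where $\cL^{-1}$ takes values in the orthogonal complement of $W$ in $\dot H^1$. Then
\[
Ae_k=A_ke_k,\qquad A_k=1-\frac4{k(k+3)}\ge\frac35\qquad(k\ge2).
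\]
By Hardy's inequality, multiplication by $W$ maps $L^2$ and $\dot H^1$ to $\dot H^{-1}\cap L^2$. Hence $K$ maps both spaces to $H^2$. As $A^{-1}=1+K+KA^{-1}K$ on the range of $\Pi$, the operator $A$ is invertible on $\Pi\dot H^1$. Conjugating $K$ by a dilation amounts to rescaling $W$, which changes $K$ smoothly in operator norm. Therefore $B$ and $[D,B]$ are bounded from $L^2$ and from $\dot H^1$ to $H^1$.

\begin{Lemma}\label{lem:spec}
(i) If $f=\Pi f\in L^2$, then $|\la Bf,f\ra|\le\frac35\la Af,f\ra$.

(ii) If $m\in\dot H^1$ is real and $\la m,e_1\ra=\la\nabla m,\nabla e_0\ra=0$, then $\la\Delta m,e_1\ra\la m,De_1\ra\le\frac14\|\nabla m\|^2$.
\end{Lemma}

\begin{proof}
(i) With $y_k=\sqrt{A_k}\la f,e_k\ra$ we have $\la Bf,f\ra=-4\sum_{k\ge2}j_ky_ky_{k+1}$, where
\[
j_k^2=\frac{d_k^2(A_{k+1}-A_k)^2}{4A_kA_{k+1}}=\frac{16x^2}{(x-4)^2(4x-1)(x-9)},\qquad x=(k+2)^2.
\]
This sequence decreases. Moreover $j_2^2=(16/63)^2<0.3\cdot0.22$ and $j_3^2=625/43659<0.08\cdot0.18=0.12^2$. Thus
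\[
2\sum_{k\ge2}j_k|y_ky_{k+1}|\le(0.3y_2^2+0.22y_3^2)+(0.08y_3^2+0.18y_4^2)+0.12\sum_{k\ge4}(y_k^2+y_{k+1}^2)\le0.3\sum_{k\ge2} y_k^2.
\]

(ii) Let $E_1=\frac12DW^2=2W^3-W^2=e_1/\sqrt5$, $\Phi_2=-2r^{-2}\log W$ and $\Phi_1=W/4-\Phi_2$. Then $-8\Delta\Phi_2=W^2$ and $-8\Delta\Phi_1=E_1$. By \eqref{alg}, the Gram matrix of $W^2,\Phi_1,E_1,\Phi_2$ for the inner product $(f,g)=\frac43\la\nabla f,\nabla g\ra$ is
\begin{equation}\label{gram}
\begin{pmatrix}
8/15&0&4/15&1/6\\ 0&1/12&1/30&-1/8\\ 4/15&1/30&32/105&0\\ 1/6&-1/8&0&1/4
\end{pmatrix}.
\end{equation}
The hypothesis says $(m,W^2)=(m,\Phi_1)=0$. Since $(D+2)^2W^2=-8\Delta W^2$, it implies $\la m,DE_1\ra=-2\la m,W^2\ra$. So the claim is $60(m,E_1)(m,\Phi_2)\le\frac14(m,m)$. The projections of $E_1,\Phi_2$ onto $\{W^2,\Phi_1\}^\perp$ have squared norms $83/525$ and $1/96$, and inner product $-1/30$. The best constant is therefore
\[
30\Big(\sqrt{\tfrac{83}{525\cdot96}}-\tfrac1{30}\Big)=\tfrac12\sqrt{\tfrac{83}{14}}-1<\tfrac14.\qedhere
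\]
\end{proof}

We next define the correction to the profile. By \eqref{alg} and \eqref{gram}, the function $m_2=-8W^2+12W-16\Phi_2$ satisfies
\begin{equation}\label{m2}
\Delta m_2=(D+1)DW^2,\qquad\la m_2,e_1\ra=0;\qquad\text{also}\quad\|DW^2\|_{\dot H^{-1}}^2=16.
\end{equation}
Let $N_2=A^{-1}\Pi m_2\in\Pi\dot H^1$. Then $N_2=\Pi m_2+2W\varphi$ with $\varphi\in\dot H^1$ and $\cL\varphi=WN_2$. Hence $|\varphi|\les r^{-1}$, and the equation gives $|\partial_r^j\varphi|\les r^{-1-j}$ for large $r$ and $j\leq2$. Thus $N_2$ is smooth and
\begin{equation}\label{N2}
N_2=-64r^{-2}\log r+O(r^{-2})\quad(r\to\infty),\qquad|DN_2|+\la r\ra|\partial_rDN_2|\les\la r\ra^{-2}.
\end{equation}

\subsection{The resonance of a nearby potential}
Let $N$ be real with $\|N-W^2\|\les\delta\ll1$. By \eqref{basis} and perturbation theory, the top eigenvalue $\Lambda=1+\beta$ of the compact operator $(-\Delta)^{-1}N$ on $\dot H^1_{rad}$ is simple and separated from the rest of the spectrum. It depends analytically on $N\in L^2$, and so does its eigenfunction $P>0$, normalized by $\|\nabla P\|=1$. We put
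\[
G=P^2,\qquad\hat N=N/\Lambda,\qquad\hat H=-\Delta-\hat N.
\]
Then $\hat HP=0$, $\int\hat NP^2=1$ and $\Lambda'[N]p=\la G,p\ra$. These definitions commute with the scaling $N\mapsto\lambda^2N(\lambda\,\cdot)$. For radial $w\in\dot H^1$ write
\begin{equation}\label{gs}
w=Pf=aP+w^\perp,\qquad a=\int\hat NPw,\qquad g=Pf_r.
\end{equation}
The ground state representation and the spectral gap give
\begin{equation}\label{gap}
\la\hat Hw,w\ra=\|g\|^2\sim\|\nabla w^\perp\|^2.
\end{equation}

\begin{Lemma}\label{lem:P}
Let $\|N-W^2\|_{H^1}\les\delta$, and put $\sigma=\|N-W^2\|_{\dot H^1}+|\beta|$.
\begin{itemize}
\item[(a)] $\|P-W\|_{\dot H^1\cap\dot H^3}+\|P_r-W_r\|_{L^\infty}\les\delta$, and $rP_r/P=-2(1-W)+O(\delta)$.
\item[(b)] The derivatives $P':\dot H^{-1}\to\dot H^1$, $G':\dot H^{-1}\to H^1$, $G':L^2\to H^2$ and $G'':L^2\times L^2\to H^1$ are uniformly bounded.
\item[(c)] For $p\in L^2$ let $\phi=P'p/P$. Then $|\phi|\les(1+|\log r|)\|p\|$. Moreover $r|\phi_r|\les\|\hat N'p\|_{L^2(|x|<r)}$ for $r\le1$, and $r|\phi_r|\les\|\hat N'p\|_{L^2(|x|>r)}$ for $r\ge1$.
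\item[(d)] If $\la N,e_1\ra=0$, then $\|P-W\|_{\dot H^1}\les\sigma$, $|\la\hat N-W^2,e_0\ra|\les\sigma^2$, and
\[
G=W^2+K\hat N+O_{\dot H^1\cap\dot H^2}(\sigma^2).
\]
\item[(e)] If in addition $r\nabla N\in L^2$, then $\|G'DW^2-DW^2\|\les\sigma$.
\end{itemize}
\end{Lemma}

\begin{proof}
(a) The first bound follows by elliptic regularity from $\hat HP=0$ and $N\in H^1\subset L^4$. For $P_r$ we use the formula $r^3P_r=-\int_0^r\hat NP\tilde r^3d\tilde r$. This also gives the last claim for $r\le1$. For $r\ge1$, the equation
\[
k(r)=\frac1{r^2W^2}\int_r^\infty\big(\hat N-W^2+\tilde r^{-2}k^2\big)W^2\tilde r^3d\tilde r
\]
has a solution $k=O(\delta)$ by contraction. Then $W\exp\int k\,dr/r$ solves $\hat H\tilde P=0$ and is $O(r^{-2+C\delta})$. Any independent solution is $\gtrsim r^{-C\delta}$ at infinity, and hence not in $L^4$. So $\tilde P$ is a multiple of $P$.

(b) We have $\hat HP'=\hat N'P$ and $\hat HP''=\hat N''P+2\hat N'P'$. Multiplication by $P\in L^\infty\cap\dot W^{1,4}$ is bounded on $\dot H^{\pm1}$ and maps $\dot H^1$ to $H^1$. Now use \eqref{gap}, and note that $\Delta P'p\in L^2$ if $p\in L^2$.

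(c) The equation for $P'$ reads $\dv(P^2\nabla\phi)=-(\hat N'p)P^2$. Thus
\begin{equation}\label{phir}
r^3P^2\phi_r=-\int_0^r(\hat N'p)P^2\tilde r^3d\tilde r=\int_r^\infty(\hat N'p)P^2\tilde r^3d\tilde r .
\end{equation}
Apply Cauchy--Schwarz and (a), and use $|\phi(1)|\les\|P'p\|_{\dot H^1}$.

(d) Write $P=(1+c)W+P_1$ with $P_1\perp W$ in $\dot H^1$, so that $\cL P_1=(\hat N-W^2)P$. Testing with $P_1$ gives $\|\nabla P_1\|\les\sigma$, whence $|c|\les\sigma^2$. Testing with $W$ gives $\la\hat N-W^2,PW\ra=0$, and the second claim follows from Hardy's inequality.

Next let $\varphi\perp W$ in $\dot H^1$ and $\cL\varphi=F$. The formula \eqref{phir}, with $W$ and $\varphi/W$ in place of $P$ and $\phi$, gives
\[
\||\varphi|+r|\varphi_r|\|_{L^\infty}+\|\Delta\varphi\|\les\|F\|+\|r^{-2}F\|_{L^1}.
\]
For $\varphi=P_1$ the right side is $O(\sigma)$. For $\varphi=P_1-\cL^{-1}(W\Pi\hat N)$ we have
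\[
F=(\hat N-W^2)(P-W)+\la\hat N-W^2,e_0\ra W^3,
\]
so the right side is $O(\sigma^2)$. Expanding $P^2$ proves the last claim.

(e) By scaling, $G'DN=DG$. By (a) and (d), $\|DG-DW^2\|\les\sigma$. By (a) and (c), $\|rG'p\|\les\|p\|$. As $G'$ is symmetric, duality gives $\|G'D(N-W^2)\|\les\sigma$.
\end{proof}

\section{The bootstrap}\label{sec:set}

\subsection{Decomposition of the solution}
Let $(\psi,n)$ be a radial $H^\infty$ solution with Schwartz data, such that $n$ is close in $L^2$ to the family $W_\lambda^2$. The implicit function theorem defines $\ell(t)$ by the condition $\la N,e_1\ra=0$, where
\[
u=\ell\psi(t,\ell\,\cdot),\qquad N=\ell^2n(t,\ell\,\cdot),\qquad p=\ell^3\dot n(t,\ell\,\cdot).
\]
Put $b=-\dot\ell$ and $ds=dt/\ell$. Then
\begin{equation}\label{resc}
N_s=p-bDN,\qquad p_s=\Delta(N-|u|^2)-b(D+1)p .
\end{equation}
The letters $\beta,P,G,\hat H$ denote the objects attached to $n$ or to $N$, according to the context. We put $\hat n=n/\Lambda$, $H=-\Delta-n$ and $\phi=\dot P/P$. A statement \emph{in rescaled units} is made at a fixed time, with $x$ and $t$ both measured in units of $\ell$. In these units $n=N$ and $\dot n=p$.

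Define the scale invariant quantities $\mu$ and $\alpha$ by
\begin{equation}\label{mu}
M=\|\nabla G\|^{-2},\qquad\mu=M\big(\la\nabla n,\nabla G\ra-\la\dot n,\dot G\ra\big),\qquad\alpha=M\ddot\beta .
\end{equation}
Since $\dot\beta=\la\dot n,G\ra$, the wave equation gives
\begin{equation}\label{alpha}
\mu+\alpha=M\la\nabla|\psi|^2,\nabla G\ra .
\end{equation}
Finally let $\ka=\la p,e_1\ra/d_0$, $L=|\log\ka|$ and $\chi_\ka=\chi(\ka r)$, and decompose
\begin{equation}\label{dec}
N=W^2+N_0e_0+\ka^2N_2+\ep_0,\qquad p=\ka DW^2+p_0e_0+\ka^3\Pi(\chi_\ka DN_2)+\ep_1,
\end{equation}
with $\ep_j=\Pi\ep_j$. Let $\sm$ be the projection of $A\ep_0$ onto $e_0^\perp$ in $\dot H^1$. Then $\Pi\sm=A\ep_0$, so $\|\nabla\sm\|\sim\|\nabla\ep_0\|$, and $\sm$ satisfies the hypotheses of Lemma \ref{lem:spec}(ii).

\subsection{Parameters and hypotheses}
We fix $\eta=\frac1{30}$, $\vt=\frac1{200}$ and $\iota=\frac\vt{100}$, and put
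\[
\om=\ell^{1/3+\vt},\qquad\beta_1=\ell^{1/3+\iota}\om,\qquad h_1=\ell^{4/3-3\iota},\qquad J_1=\beta_1^2/h_1=\ell^{2\vt+5\iota}.
\]
We choose $\epsilon\ll\iota$, then $b_0\ll_\epsilon1$, and set $\delta=b_0^{1/2}$ and $\ell_0=e^{-1/b_0}$. The notation $f\lea g$ means $f\le C_\epsilon\ell^{-C\epsilon}g$, with $C$ absolute and $C_\epsilon$ independent of $b_0$. The bootstrap hypotheses are
\begin{gather}
|\log\ell|^{-2}\le\ka\le\delta,\qquad\|N-W^2\|\le\delta,\qquad\|\nabla\ep_0\|+\|\ep_1\|\le\ka^3L,\tag{B1}\label{B1}\\
\|\nabla u\|\le2,\quad\|\Delta u\|\le2,\quad\|\nabla(|u|^2-\mu G)\|\le\ka^4,\quad|\beta|\le\beta_1,\quad|\beta_s|\le\ell^{1/4},\tag{B2}\label{B2}\\
J:=\beta\dot\beta\le J_1.\tag{B3}\label{B3}
\end{gather}
In particular $1/\ka\lea1$. The quantity $J$ measures the unstable mode.

\begin{Def}
Data in $\cX$ are \emph{admissible} if \eqref{B1} and \eqref{B2} hold strictly, $\ell/\ell_0$ and $\ka/b_0$ lie in $(\frac12,2)$, and
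\begin{gather*}
\|\nabla\ep_0\|+\|\ep_1\|<b_0^3,\qquad\|N-W^2\|+\|v\|<5b_0,\qquad\|\la r\ra(\nabla N,p)\|<b_0^{-1},\\
\|\psi\|<1,\qquad\|\psi\|_{H^2(r>\ell^{0.54})}<\ell,\qquad\la\hat H\psi,\psi\ra<\ell^{4/5},\qquad\|H\psi\|<\ell^{-1/2},\\
|\beta|<\tfrac14\beta_1,\qquad\ell|\dot\beta|<\om,\qquad|\alpha|<\ell^\vt,\qquad\tfrac12M\dot\beta^2-\alpha\beta<\ell^{4/5}.
\end{gather*}
Here $\alpha$ is computed from \eqref{alpha}. Admissible data form an open subset of $\cX$.
\end{Def}

\begin{Prop}\label{prop:boot}
Suppose the data are Schwartz and admissible, and \eqref{B1}--\eqref{B3} hold on $[0,T_1]$. Then \eqref{B1} and \eqref{B2} hold strictly on $[0,T_1]$, and $\dot J>0$ whenever $J=J_1$.
\end{Prop}

The hypotheses of this proposition are in force until the end of Section \ref{sec:wave}, where its proof is completed.

\subsection{First consequences}

\begin{Lemma}\label{lem:mod}
Let $q=p-\ka DW^2$. In rescaled units,
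\begin{gather}
|N_0|\les\ka^4,\qquad|p_0|+|b-\ka|\les\ka^3,\qquad\|q\|\les\ka^3L,\qquad\|N-W^2\|_{\dot H^1}+|\mu-1|\les\ka^2,\label{mod1}\\
N-\mu G=\ka^2m_2+\sm+O_{\dot H^1\cap\dot H^2}(\ka^4),\label{mod2}\\
d_0\ka_s=\la\Delta\sm,e_1\ra+O(\ka^4L)=O(\ka^3L).\label{mod3}
\end{gather}
Moreover $\|r\nabla_{t,x}n\|\lea1$, and $\|p\|_{L^2(|x|>r)}\les\ka^{-1}r^{-1/2}$ for $r\ge1$.
\end{Lemma}

\begin{proof}
Lemma \ref{lem:P}(d) gives $|N_0|\les|\beta|+(|N_0|+\ka^2)^2$, so $|N_0|\les\ka^4$. Differentiating $\la N,e_1\ra=0$ gives $d_0\ka=b(d_0+O(\ka^2))$. The bound for $p_0$ follows from $\la p,G\ra=\beta_s$ and $\|G-W^2\|\les\ka^2$. Finally
\[
\mu-1=M\big(\la\nabla(N-G),\nabla G\ra-\la p,G'p\ra\big)=O(\ka^2).
\]
This proves \eqref{mod1}.

We next prove the weighted bounds. Let $\varpi=r(r+\ell)^{\tau-1}$ with $\tau\in\{\frac12,1\}$. By \eqref{B2}, $\|r\Delta|\psi|^2\|\les\|\nabla\psi\|\|\Delta\psi\|\les\ell^{-1}$. The energy inequality for the wave equation gives
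\[
\tfrac d{dt}\|\varpi\nabla_{t,x}n\|\les\ell^{\tau-1}\big(\|\nabla_{t,x}n\|+\|r\Delta|\psi|^2\|\big)\les\ell^{\tau-2}.
\]
For $\tau=1$ the integral in time is $O(|\log\ell|^3)$. So $\|r\nabla_{t,x}n\|\lea1$, and Lemma \ref{lem:P}(e) applies.

By Lemma \ref{lem:P}(d), $N-\mu G=\ka^2m_2+\sm+\nu e_0+O(\ka^4)$ for some $\nu\in\R$. The definition of $\mu$ says $\la\nabla(N-\mu G),\nabla G\ra=\la p,G'p\ra$. By \eqref{m2}, the left side is $\ka^2d_0^2+\nu\|\nabla e_0\|^2+O(\ka^4+|\nu|\ka^2)$. By Lemma \ref{lem:P}(e) and $q\perp e_1$, the right side is $\ka^2d_0^2+O(\ka^4)$. So $\nu=O(\ka^4)$, which is \eqref{mod2}. Pairing the second equation of \eqref{resc} with $e_1$ and using \eqref{m2} gives \eqref{mod3}.

It follows that $\ell^{-1/2}/\ka$ has time derivative $\sim\ell^{-3/2}$. The case $\tau=\frac12$ now gives the last claim.
\end{proof}

\begin{Lemma}\label{lem:phi}
The following holds in rescaled units, for an absolute constant $R_0$.
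\begin{itemize}
\item[(a)] $|\phi|\les\ka(1+|\log r|)$ and $r|\phi_r|\les\ka$. Further, $r|\phi_r|\les\ka^2$ for $r\le\ka$, and $r|\phi_r|\lea\ell^{1/4}+r^{-1/2}$ for $r\ge1$.
\item[(b)] $\phi\le-0.9\ka$ for $R_0\le r\le1/\ell$, and $|\dot\phi|\lea1+1/r$ for $r\le1/\ell$.
\item[(c)] $\dot\mu=\mu\cc+O(\|\nabla(|u|^2-\mu G)\|)$ for a function $\cc(t)$ with $|\cc|\les\ka^2$ and $|\dot\cc|\les1$.
\end{itemize}
\end{Lemma}

\begin{proof}
We have $\Lambda\partial_t\hat n=p-\dot\beta\hat n$. So for $r\ge1$,
\begin{equation}\label{tail}
\|\partial_t\hat n\|_{L^2(|x|>r)}\les\min(\ka r^{-2}+\ka^2,\ \ka^{-1}r^{-1/2})+\ell^{1/4}.
\end{equation}
Also $\|\partial_t\hat n\|_{L^2(|x|<\ka)}\les\ka^2$. Thus (a) follows from Lemma \ref{lem:P}(c).

By analyticity and scaling, $\dot P=\ka(W+rW_r)+O_{\dot H^1}(\delta\ka)$. Hence $\phi(R_0)=-\ka(1+O(R_0^{-2})+O(\delta R_0))$. By \eqref{tail}, $\int_{R_0}^{1/\ell}|\phi_r|\,dr\les\ka R_0^{-2}+\ka^2L$. This proves the first part of (b).

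Next, $\ddot n=\Delta m$ with $m=N-|u|^2$ and $\|\nabla m\|\les1$. By Lemma \ref{lem:P}(b),
\begin{equation}\label{Gbd}
|\ddot\beta|+\|\ddot P\|_{\dot H^1}+\|G\|_{H^3}+\ka^{-1}\|\dot G\|_{H^2}+\|\ddot G\|_{H^1}\les1.
\end{equation}
This bounds $\dot\phi=\ddot P/P-\phi^2$ for $r\le1$. For $r\ge1$, differentiate the last expression in \eqref{phir} in time, and use $\partial_t^2\hat n=\Lambda^{-1}\Delta m+O_{L^2}(1)$. One integration by parts gives $|\partial_r\dot\phi|\les|m_r|+r^{-1}(1+\log r)$. Since $\int_1^\infty|m_r|\,dr\les1$, (b) follows.

For (c), note that $\partial_t\la\dot n,\dot G\ra=2\la\ddot n,\dot G\ra+\Lambda'''[\dot n,\dot n,\dot n]$. Thus $\dot\mu=\mu\cc-2M\la\nabla(|u|^2-\mu G),\nabla\dot G\ra$, where we define
\[
\mu\cc=\frac{\dot M}M(\mu-1)+M\Big(\la\dot G-\dot n,\Delta G\ra+\big\la\nabla\big(3n-(1+2\mu)G\big),\nabla\dot G\big\ra-\Lambda'''[\dot n,\dot n,\dot n]\Big).
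\]
By \eqref{mod1} and Lemma \ref{lem:P}(e), each term is $O(\ka^2)$. Each has a bounded time derivative, by \eqref{Gbd} and Lemma \ref{lem:P}(b).
\end{proof}

\section{The parabolic region: estimates for $\psi$}\label{sec:schr}

In this section we use the original variables unless we say otherwise. By Lemma \ref{lem:mod},
\begin{equation}\label{clock}
\tfrac d{dt}(\ell/\ka)=-1+O(\ka L).
\end{equation}
So we can fix $T_0>T_1$ such that $\gamma=(T_0-t)^{-1}$ satisfies $0.9\le\gamma\ell/\ka\le1.1$ on $[0,T_1]$. Put
\[
\rho=\gamma^{-1/2-\eta},\qquad\cA=\{\rho/2\le r\le16\rho\}.
\]
Up to factors $\ell^{\pm C\epsilon}$, we have $\gamma=\ell^{-1}$, $\rho=\ell^{1/2+\eta}$, and $P=\ell(\ell+r)^{-2}$ for $r\le1$. Also $M\sim\ell^2$, $|\dot M|\les\ell$ and $|\dot\mu|+\|\partial_t\hat n\|\les\ell^{-1}$.

If $k$ is a power of $\ell$, we write $f\prec k$ when $\int_I|f|\,dt\lea\ell k$ for every time interval $I$ of length at most $\ell$. Note that $\ell$ is essentially constant on such an interval, and that $\ell$ halves within a time $\lea\ell$.

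We use two virial identities. For a radial field $\xi(t,r)\partial_r$ let $\cV_\xi(w)=\im\int\xi\bar ww_r$, and write $\xi'=\partial_r\xi$. If $i\partial_tw+\Delta w=F$, then
\begin{equation}\label{vir0}
\tfrac d{dt}\cV_\xi=\cV_{\dot\xi}+\int2\xi'\Big|w_r+\frac{3w}{2r}\Big|^2+\frac12\Big(\frac{3\xi}{r^3}-\xi'''\Big)|w|^2+\la F,2\xi w_r+w\dv\xi\ra.
\end{equation}
If instead $i\partial_tw-\hat Hw=F$, then with $g$ as in \eqref{gs} and $\sd=P^{-2}\dv(P^2\xi)$,
\begin{equation}\label{vir1}
\tfrac d{dt}\cV_\xi=\cV_{\dot\xi}+\int2\xi'|g|^2+\sd_r\re(\bar wg)+\la F,2\xi g+\sd w\ra.
\end{equation}
To see \eqref{vir1}, insert $\hat Hw=-P^{-1}\dv(P^2\nabla f)$ into $\la\hat Hw+F,2\xi w_r+w\dv\xi\ra$ and integrate by parts.

\subsection{Removing the outgoing radiation}
The energy already radiated by $\psi$ does not tend to zero, so we separate it from the soliton. Fix a smooth function $\sigma_0$ which vanishes on $[0,8]$, increases on $[8,9]$, is positive on $(8,\infty)$, equals $1$ on $[16,\infty)$, and has $\int_0^{16}\sigma_0=16$. Put
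\[
\sigma=\sigma_0(r/\rho),\qquad X=\int_0^r\sigma\,d\tilde r,\qquad V=(1-\chi(r/\rho))n,\qquad\cL_V=i\partial_t+\Delta+V,\qquad\chi_1=\chi(r/4\rho).
\]
Then $X=r$ for $r\ge16\rho$, $X\les r\sigma$ and $\|V\|\les\delta$. Define $z$ and $w$ by
\[
\cL_Vz=i\gamma\sigma(\psi-z),\qquad z(0)=(1-\chi(r/\rho))\psi(0),\qquad w=\psi-(1-\chi_1)z.
\]
Thus $w=\psi$ for $r\le4\rho$, and $w(0)=\chi_1\psi(0)$. With $\tilde w=\gamma\sigma w$ we have
\begin{equation}\label{weq}
i\partial_tw-Hw+i\gamma\sigma w=S:=[i\partial_t+\Delta,\chi_1]z,\qquad\cL_Vz=i\tilde w.
\end{equation}
From now on $a,f,g,w^\perp$ refer to this $w$. We also set
\begin{gather*}
\zeta=(\Delta+V)z-\tfrac i2\gamma Xw_r,\qquad Q=\|w\|_{\dot H^1(\cA)},\qquad\|g\|_*=\|\la r/\ell\ra^{-1/2}g\|,\\
Z(t)=\|(\tilde w,\zeta,z)\|_{(L^\infty L^2\cap L^2L^4)([0,t])}.
\end{gather*}
Initially $\|g\|\les\ell^{2/5}$ and $Z\les1$. We run a second continuity argument, under the assumption
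\begin{equation}\label{A}
\|g\|\le\om,\qquad Z\le\ell^{-1/2}\om.\tag{A}
\end{equation}
Lemmas \ref{lem:ext} and \ref{lem:energy} improve both bounds, so that \eqref{A} and all the lemmas of this section hold on $[0,T_1]$. By \eqref{gap} and \eqref{A},
\[
|a|\les1,\qquad\|\nabla w^\perp\|+\|w\|_{\dot H^1(r>\rho/2)}\les\om,\qquad\|w\|_{L^2(r<R)}\lea\ell+R\om\quad(R\le1).
\]
Note also that $\ell/\rho\le\ell^\eta\om$.

\begin{Lemma}\label{lem:ext}
We have $Q^2\prec\ell^{\eta/2}\om^2$ and $Z^2\lea\ell^{\eta/2-1}\om^2$. Moreover $|\la S,w\ra|\lea\ell^\eta\om^2$ and $\la\dot S,w\ra\prec\ell^{\eta/4-1}\om^2$.
\end{Lemma}

\begin{proof}
\emph{Step 1: pointwise bounds.} Integrate $\Delta z=\zeta-Vz+\frac i2\gamma Xw_r$ over a ball, and integrate the last term by parts. Using $X\les r\sigma$, we get for $r\le2$
\[
|z_r|\les r|\tilde w|+r^{-1}(\|\zeta\|+\|\tilde w\|)+\delta r^{-1-\epsilon}\sup_{\tilde r\le2}\tilde r^\epsilon|z(\tilde r)|.
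\]
Integrate from a point of $[1,2]$ where $|z|\les\|z\|$. As $\delta\ll\epsilon$, we obtain
\begin{equation}\label{zpt}
\sup_{r\le2}r^\epsilon|z|\les_\epsilon\|\zeta\|+\|\tilde w\|+\|z\|\les Z.
\end{equation}
On the support of $S$ we have $\tilde w=0$, so $|z|+\rho|z_r|\lea Z$ there. Hence $\|S\|\lea Z$, and $|\la S,w\ra|\lea\rho ZQ\lea\ell^\eta\om^2$.

\emph{Step 2: Morawetz estimate.} Let $\Xi(r)=r^{5/2}(1+r^\tau)^{-2/\tau}$ with a small absolute constant $\tau>0$. Then $k=r\Xi'/\Xi\in[\frac12,\frac52]$, and
\[
r^3\Xi'''/\Xi=k(k-1)(k-2)+O(\tau)\le2.
\]
Apply \eqref{vir0} with $\xi=\rho\,\Xi(r/\rho)\chi(r/\rho_2)$, where $\rho_2=\gamma^{-1/2}$, and $F=-nw-i\gamma\sigma w+S$. On $r\le\rho_2$ the integrand in \eqref{vir0} is $\gtrsim\frac\xi r(|w_r|^2+|w|^2/r^2)$, and $\xi/r\sim1$ on $\cA$.

The term $-\int n\dv(\xi|w|^2)$ is bounded by a constant times
\[
\sum_{R\text{ dyadic}}\frac{\xi(R)}R\|n\|_{L^2(r\sim R)}\|w\|_{\dot H^1(r\sim R)}^2.
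\]
The part $R\ge C\ell$ is absorbed if $C$ is large. The remaining part is $\les(\ell/\rho)^{3/2}\le\ell^{7/10}\le\ell^{\eta/2}\om^2$. The region $r\sim\rho_2$ contributes $\les(\rho/\rho_2)^{1/2}\om^2\lea\ell^{\eta/2}\om^2$, and $S$ contributes $\lea\rho ZQ$. Finally $|\cV_\xi|$, $\gamma^{-1}|\cV_{\dot\xi}|$ and $\gamma^{-1}$ times the damping term are all
\[
\lea\ell^2+\rho^{1/2}\rho_2^{3/2}\om^2\lea\ell^{1+\eta/2}\om^2.
\]
Integration over $I$ gives $Q^2\prec\ell^{\eta/2}\om^2$.

On the support of $S$ we have $\dot z=i\zeta$. After an integration by parts,
\[
|\la\dot S,w\ra|\lea(\|\zeta\|_{L^4}+\gamma\rho Z)Q.
\]
Since $\|\zeta\|_{L^4}^2\prec\ell^{-2}\om^2$ by \eqref{A}, the last claim of the lemma follows.

\emph{Step 3: Strichartz estimates.} As $\|V\|\les\delta$, the endpoint estimate \cite{KT} extends to $\cL_V$:
\[
\|\varphi\|_{L^\infty L^2\cap L^2L^4}\les\|\varphi(0)\|+\|\cL_V\varphi\|_{L^2L^{4/3}+L^1L^2}.
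\]
We use $\dot\gamma=\gamma^2$ and $[\Delta,X\partial_r]=2X'\partial_r^2+(X''+3X'/r+3X/r^2)\partial_r$. These give
\begin{align*}
\cL_V\tilde w&=\gamma[i\partial_t+\Delta,\sigma]w+i\gamma^2\sigma(1-\sigma)w=:F_1,\\
\cL_V\zeta&=i\dot Vz+iV\tilde w+\tfrac i2\gamma XV_rw+F_2.
\end{align*}
The terms with $w_{rr}$ have cancelled because $X'=\sigma$. Both $F_j$ are supported in $\cA$ and bounded by $C\gamma(\rho^{-1}|w_r|+\rho^{-2}|w|)$. So $\|F_j\|_{L^{4/3}}\les\gamma Q$. By Lemma \ref{lem:mod} and \eqref{zpt},
\begin{equation}\label{Vdot}
\|\dot Vz\|_{L^{4/3}}\les\|r\dot n\|\|z/r\|_{L^4(r>\rho)}+\gamma\rho\|z\|_{L^\infty(\cA)}\lea\gamma\rho\big(\|\zeta\|+\|\tilde w\|+\|z\|\big)+\|z\|_{L^4(r>1)}.
\end{equation}
The two other potential terms have $L^{4/3}$ norm $\les\||V|+r|V_r|\|\,\|\tilde w\|_{L^4}\lea\|\tilde w\|_{L^4}$.

The Strichartz estimate applies to $\zeta$. Indeed, on compact time intervals $\zeta$ is bounded in $\la x\ra L^2$ and $V\zeta$ is bounded in $L^2$, so Duhamel's formula for the free group shows that $\zeta\in C_tL^2$. Now $\|\tilde w\|_{L^1L^2}\les1$ by \eqref{A}, so the Strichartz norm of $z$ is $O(1)$. Estimating first $\tilde w$ and then $\zeta$, we get
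\[
Z(t)^2\lea1+\int_0^t\big(\gamma^2Q^2+\gamma^2\rho^2Z^2\big)\,dt'\lea\ell^{\eta/2-1}\om^2.\qedhere
\]
\end{proof}

\subsection{Pointwise bounds in time}

\begin{Lemma}\label{lem:pt}
\begin{itemize}
\item[(a)] $\big|\mu+\alpha-|a|^2\big|\lea\|g\|_*+\om^2$, and $\big|\int\hat n|w|^2-|a|^2\big|\les\om^2$.
\item[(b)] If $0<h\le\min(t,\rho^2)$, then
\[
|a(t)-a(t-h)|+|\alpha(t)-\alpha(t-h)|\lea\om(1+\sqrt h/\ell).
\]
If also $h\ge\ell^2$, then $\big|\int_{t-h}^t\beta a\,dt'\big|\lea\ell\sqrt h\,\om$.
\item[(c)] $|\alpha|\lea\ell^\vt$ and $\ell|\dot\beta|\lea\om$.
\end{itemize}
\end{Lemma}

\begin{proof}
(a) The second claim holds because $\int\hat nPw^\perp=0$. For the first we use rescaled units. Integrating $f_r=g/P$ gives $|f(r)-f(1)|\les(r^{-1}+r^{7/4})\|g\|_*$. As $a=\int\hat NP^2f$, it follows that $|w^\perp|\les(1+r^{-1})\|g\|_*$. Moreover $\Delta G=2P_r^2-2\hat NP^2$ satisfies $\|\Delta G\|_{L^2(r>R)}\les R^{-3}$. So in \eqref{alpha} we may replace $\psi$ by $w$, with an error $\les(\ell/\rho)^3\le\om^2$. Now expand $|aP+w^\perp|^2$.

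(b) Let $R=\max(\ell,\sqrt h)$, and let $\varphi$ be $\chi(r/R)$ or $\chi(r/R)-\chi(2r/R)$. Then
\[
\frac d{dt}\int\psi P\varphi=i\beta\int\hat nP\psi\varphi-i\int Pg\varphi_r+\int\phi P\psi\varphi .
\]
The last two terms are $\lea\ell\om/R+\ell+R\om\lea\ell\om/R$. The first term is $i\varphi(0)\beta a$, up to an error $\lea\beta_1\ell/R$. On the left, $\int\psi P\varphi=a\int P^2\varphi$ up to an error $\lea\ell R\om$. The factor $\int P^2\varphi$ is $\ell^2$ up to $\ell^{\pm C\epsilon}$, and its time derivative is $\lea\ell$.

The second choice of $\varphi$ now gives the bound for $a$. The first choice then gives the bound for $\int\beta a$. The bound for $\alpha$ follows from (a) and $|\dot\mu|\les1/\ell$.

(c) Take $h=\ell^{4/3}$, so that $\alpha$ varies by $\lea\ell^\vt$ on $[t-h,t]$. By the mean value theorem this interval contains a point where $|\alpha|\les\ell^2\beta_1/h^2\le\ell^\vt$, and a point where $\ell|\dot\beta|\les\ell\beta_1/h\le\om$. Both claims follow. For $t<h$ use the initial bounds instead.
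\end{proof}

\begin{Lemma}\label{lem:H2}
We have $\|g/r\|_{L^2(r<\ell)}\lea\om/\ell$. In rescaled units, with $u^\perp=u-aP$,
\[
\|\Delta u^\perp\|+\|\nabla(|u|^2-|a|^2G)\|\lea\om,\qquad\|\Delta(|u|^2-|a|^2G)\|\prec\om .
\]
\end{Lemma}

\begin{proof}
Let $\psi_1=\dot\psi-\Lambda\chi(r/\rho)\phi\psi$. The second term has norm $\lea\rho\om/\ell$. Since $\Delta\phi+2\phi_rP_r/P=-\partial_t\hat n$, we have on $r<\rho$
\[
(i\partial_t-H)\psi_1=-\dot\beta\hat n\psi-2\Lambda\phi_rg-i\partial_t(\Lambda\phi)\psi.
\]
On $r>\rho$ the source has $L^2$ norm $\lea(\ell\rho)^{-1}\le\om/\ell^2$, because $|\psi|\les1/r$. On $r<\rho$, Lemmas \ref{lem:phi} and \ref{lem:pt} show that the first and third terms have norm $\lea\om/\ell^2$. The same holds for the second term on $r\ge\ka\ell$.

For $r\le\ell$, the formula $r^3Pg=-\int_0^rP\hat H\psi\,\tilde r^3d\tilde r$ and Hardy's inequality give
\[
\|g/r\|_{L^2(r<\ell)}\les\|\hat H\psi\|\les\|\dot\psi\|+\beta_1/\ell.
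\]
On $r\le\ka\ell$ we have $r|\phi_r|\les\ka\gamma$. Therefore
\[
\tfrac d{dt}\|\psi_1\|\le C\delta\gamma\|\psi_1\|+C_\epsilon\ell^{-C\epsilon}\om/\ell^2.
\]
With the initial bound this gives $\|\dot\psi\|+\|\psi_1\|\lea\om/\ell$, and the first claim follows.

On an interval of length $c\ell^2$, with $c$ small, the potential $n=W_\lambda^2+O_{L^2}(\delta)$ is perturbative in the Strichartz estimate. So $\|\psi_1\|_{L^2L^4}\lea\om/\ell$ on such an interval. Summing over intervals, $\|\ell^2\psi_1\|_{L^4}^2\prec\om^2$.

Now pass to rescaled units. We have shown that $\|\hat Hu^\perp\|\lea\om$ and $\|\hat Hu^\perp\|_{L^3(r<2)}\prec\om$. Furthermore $\|u^\perp\|_{L^4(r<2)}+\|u^\perp\|_{L^\infty(r>1)}\les\om$. Indeed $u^\perp=w^\perp$ for $r\le\rho/\ell$, and $|u^\perp|\les1/r$ beyond. Hence $\|\Delta u^\perp\|\lea\om$. Interior $W^{2,3}$ estimates give $\|u^\perp\|_{L^\infty}\prec\om$. The remaining claims follow by differentiating $2P\re(\bar au^\perp)+|u^\perp|^2$, using $\|\nabla u^\perp\|_{L^4}\les\|\Delta u^\perp\|$.
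\end{proof}

\subsection{Radiation damping}
On average in time, the bounds just obtained improve by a power of $\ell$.

\begin{Lemma}\label{lem:damp}
We have $\|g\|_*^2\prec\ell^{\eta/2}\om^2$, $\ \ell^2\dot\beta^2\prec\ell^{2\vt/3}\om^2$ and $\alpha\beta_1\prec\ell^{\vt/9}\om^2$.
\end{Lemma}

\begin{proof}
Fix an interval $I$ with $|I|\le\ell$, and a constant $0<h\le h_2:=\ell^{4/3-\vt/3}$. Write $f^-=f(t-h)$ and $[f]=f-f^-$. The times $t<h_2$ contribute negligibly, by the pointwise bounds, and we discard them. By Lemma \ref{lem:phi} and the bound $|P_r/P|\les1/\ell$,
\[
\|P/P^--1\|_{L^\infty(r<1)}\lea h/\ell,\qquad|[P_r/P]|\les h/(\ell r).
\]

\emph{Step 1: a virial estimate for differences.} On $r\le2\rho$ we have
\[
i\dot f+\Delta f+2(P_r/P)f_r+\beta\hat nf+i\phi f=0.
\]
Hence $k=P[f]$ solves
\[
i\partial_tk-\hat Hk=F:=-P\big([\beta\hat nf]+2[P_r/P]f_r^-+i[\phi]f^-\big).
\]
Moreover $\|(k-[a]P)/r\|_{L^2(r<2\rho)}+\|P[f_r]\|_{L^2(r<2\rho)}\les\om$. We apply \eqref{vir1} to $k$, with
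\[
\xi=\chi(r/\rho)\xi_0,\qquad\xi_0=\frac1{r^3P^2}\int_0^rP^2\tilde r^3d\tilde r.
\]
Then $\sd=1$ for $r\le\rho$, $|\xi|\lea r$ and $|\dot\xi|\lea(r+\ell)/\ell$. Let $\nu=4+2rP_r/P=4W(r/\ell)+O(\delta)$. Then $\xi_0'=1-(\nu-1)\xi_0/r$. Since $W$ decreases, $\xi_0/r\le(\nu-C\delta)^{-1}$ wherever $\nu\ge1$. So $\xi_0'\ge\frac15$ everywhere.

The cut-off terms are $\lea Q^2+(Q^-)^2$. The quantities $\ell^{-1}\cV_\xi$, $\cV_{\dot\xi}$ and the contribution of $[\phi]$ are $\lea\rho^2\om^2/\ell\lea\ell^{2\eta}\om^2$. The contribution of $[P_r/P]$ is
\[
\lea\frac h\ell\big(\om^2+|[a]|\,\|g^-\|_*\big)\lea\ell^{1/4}\om^2+\frac{h^{3/2}}{\ell^2}\om\|g^-\|_*.
\]
In the contribution of $[\beta\hat nf]$, all terms containing $w^\perp$, $g$, $[\hat n]$ or the cut-off are $\lea\beta_1(\om+h/\ell)\le\ell^{1/4}\om^2$. What remains is
\[
-\re\big(\overline{[\beta a]}\,[a]\big)=-\tfrac12[\beta][|a|^2]-\tfrac12(\beta+\beta^-)|[a]|^2.
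\]
By Lemma \ref{lem:pt}, the last term is $\lea\beta_1(1+h/\ell^2)\om^2$, and $[|a|^2]=M[\ddot\beta]$ up to an error $\lea\om+h/\ell$. Integration by parts in time turns $-\frac12M[\beta][\ddot\beta]$ into $\frac12M[\dot\beta]^2$, with errors $\lea\ell\beta_1\om$. This term has the same sign as $\xi_0'$. With Lemma \ref{lem:ext} we conclude
\begin{equation}\label{diff}
\int_I\Big(\|P[f_r]\|_{L^2(r<\rho)}^2+\ell^2[\dot\beta]^2\Big)dt\lea\ell\Big(\ell^{\eta/2}+\frac{\beta_1h}{\ell^2}\Big)\om^2+\frac{h^{3/2}}{\ell^2}\om\int_I\|g^-\|_*\,dt.
\end{equation}

\emph{Step 2: the bound for $g$.} For $h\le h_0:=\ell^{3/2}$ the right side of \eqref{diff} is $\lea\ell^{1+\eta/2}\om^2$. Let $\mathrm{Av}$ be the time average over $[t-h_0,t]$. Then
\[
g=\frac1{h_0}\int_0^{h_0}P[f_r]\,dh+P\,\mathrm{Av}f_r,
\]
and the first term is controlled by \eqref{diff}. For the second, we average the identity
\[
r^3P^2f_r=-\int_0^r\big(i\partial_t(P\psi)-i\phi P\psi+\beta\hat nP\psi\big)\tilde r^3d\tilde r.
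\]
For $r\le\ell^{1-\eta}$ we have $\int_0^rP|\psi|\tilde r^3d\tilde r\lea\min(r,\ell)^2$. This gives $r^3|\mathrm{Av}(P^2f_r)|\lea\ell^{1/2}\min(r/\ell,1)^2$. Hence
\[
\|P\,\mathrm{Av}f_r\|_{L^2(r<\ell^{1-\eta})}\lea\ell^{1/2-\eta}\le\ell^\eta\om.
\]
The region $r>\ell^{1-\eta}$ contributes at most $\ell^\eta\om^2$ to $\|g\|_*^2$. This proves the first claim.

\emph{Step 3: the bounds for $\dot\beta$ and $\alpha$.} By Step 2, the right side of \eqref{diff} is $\lea\ell^{1+2\vt/3}\om^2$ for all $h\le h_2$. Now
\[
\dot\beta=\frac1{h_2}\int_0^{h_2}[\dot\beta]\,dh+\frac{\beta(t)-\beta(t-h_2)}{h_2},\qquad\frac{\ell\beta_1}{h_2}\le\ell^{\vt/3}\om.
\]
This gives the second claim. Finally, Lemma \ref{lem:pt}(b) with $h=\ell^{4/3+2\vt/9}$ gives
\[
|\alpha|\lea\ell^2|[\dot\beta]|/h+\om\sqrt h/\ell\prec\ell^{10\vt/9}.\qedhere
\]
\end{proof}

\subsection{The energy of the fast variables}
Define
\[
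\cF=\la Hw,w\ra+\mu\beta+\tfrac12M\dot\beta^2.
\]
By Lemma \ref{lem:pt}(a),
\begin{equation}\label{F}
\cF=\|g\|^2+\tfrac12M\dot\beta^2-\alpha\beta+O(\ell^{1/4}\om^2).
\end{equation}

\begin{Lemma}\label{lem:energy}
We have $\max(\cF,0)\lea\ell^{\vt/9}\om^2$ and $\|g\|^2\lea\ell^\iota\om^2$.
\end{Lemma}

\begin{proof}
We write $\equiv$ for equality up to terms $\prec\ell^{\vt/9-1}\om^2$. By \eqref{weq},
\begin{multline*}
\tfrac d{dt}\big(\cF+2\la S,w\ra\big)=\dot\beta\Big(\mu+\alpha-\int\hat n|w|^2\Big)+\tfrac12\dot M\dot\beta^2+2\la\dot S,w\ra\\
+\beta\dot\mu-\Lambda\int\partial_t\hat n\,|w|^2-2\gamma\la\sigma w,Hw\ra.
\end{multline*}
The first three terms on the right are $\equiv0$, by Lemmas \ref{lem:ext}, \ref{lem:pt} and \ref{lem:damp}. Since $\dv(P^2\nabla\phi)=-P^2\partial_t\hat n$, we have
\[
\int\partial_t\hat n\,|w|^2=2\int\phi_r\re(\bar wg).
\]
This is $\lea\om/\ell$, so $\Lambda$ may be replaced by $1$. By Lemma \ref{lem:phi}(a), the part $r>\rho$ of the last integral is $\lea\ell^{1/5-1}\om^2$. Also
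\[
\la\sigma w,Hw\ra=\int_{r>\rho}|g|^2+O(Q^2+\beta_1\om^2).
\]
Hence
\begin{equation}\label{F1}
\tfrac d{dt}\big(\cF+2\la S,w\ra\big)\equiv\beta\dot\mu-2\int_{r<\rho}\phi_r\re(\bar wg)-2\gamma\int_{r>\rho}|g|^2.
\end{equation}

The first two terms on the right are too large. We cancel them by \eqref{vir1}, with $F=-\beta\hat nw$ and
\[
\xi=\chi(r/\rho)\xi_1,\qquad\xi_1=\frac1{r^3P^2}\int_0^r(2\phi+\cc)P^2\tilde r^3d\tilde r.
\]
Here $\cc$ is from Lemma \ref{lem:phi}(c), and $\sd=2\phi+\cc$ for $r\le\rho$. By Lemma \ref{lem:phi}, $\ell|\xi|+\ell^2|\dot\xi|\lea r+\ell$. So $|\cV_\xi|+\ell|\cV_{\dot\xi}|\lea\ell^{2\eta}\om^2$. The cut-off terms are $\lea Q^2/\ell$. Since $\int\hat nP^2=1$ and $\int\hat nP\dot P=\la\nabla P,\nabla\dot P\ra=0$, the contribution of $F$ is $-\beta|a|^2\cc$, up to an error $\lea\beta_1\om/\ell$. Thus
\begin{equation}\label{F2}
\tfrac d{dt}\cV_\xi\equiv2\int_{r<\rho}\xi_1'|g|^2+2\int_{r<\rho}\phi_r\re(\bar wg)-\beta|a|^2\cc.
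\end{equation}
By Lemmas \ref{lem:phi}(c), \ref{lem:pt} and \ref{lem:H2}, $|\dot\mu-|a|^2\cc|\lea(|\alpha|+\om)/\ell$. So $\beta(\dot\mu-|a|^2\cc)\equiv0$ by Lemma \ref{lem:damp}.

We now use that the soliton contracts. By Lemma \ref{lem:phi}, $2\phi+\cc\le-\gamma$ for $R_0\ell\le r\le\rho$. As $W\notin L^2$, it follows that $\xi_1<0$ for $R_1\ell\le r\le\rho$, with an absolute constant $R_1$. There $3+2rP_r/P<0$, so
\[
\xi_1'=2\phi+\cc-\frac{\xi_1}r\Big(3+\frac{2rP_r}P\Big)\le-\gamma.
\]
For $r\le R_1\ell$ we have $|\xi_1'|\les\ell^{-1}(1+|\log(r/\ell)|)$. By Lemmas \ref{lem:H2} and \ref{lem:damp},
\[
\int_{r<R_1\ell}(|\xi_1'|+\gamma)|g|^2\lea\ell^{-1}\om\|g\|_*\equiv0.
\]

Let $\tilde\cF=\cF+2\la S,w\ra+\cV_\xi$. By \eqref{F} and Lemma \ref{lem:damp}, $\gamma\|g\|^2\equiv\gamma\tilde\cF$. Adding \eqref{F1} and \eqref{F2}, we therefore obtain
\[
\tfrac d{dt}\tilde\cF+2\gamma\tilde\cF\le e(t),\qquad e\prec\ell^{\vt/9-1}\om^2.
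\]
The integrating factor is $\gamma^2$, and $\cF(0)\le\ell^{\vt/9}\om^2$ for admissible data. This gives the first claim. The second follows from \eqref{F} and $|\alpha\beta|\lea\ell^\vt\beta_1=\ell^\iota\om^2$.
\end{proof}

This closes \eqref{A}. We turn to the unstable mode.

\begin{Lemma}\label{lem:exit}
We have $|\beta|<\beta_1$ on $[0,T_1]$, and $\dot J>0$ whenever $J=J_1$.
\end{Lemma}

\begin{proof}
Suppose $|\beta(t)|=\beta_1(t)$. By \eqref{B3}, $\frac d{dt}\beta^2\le2J_1$. So $|\beta|\ge\beta_1/2$ on $[t-h_1/4,t]\cap[0,t]$, and in particular $t>h_1/4$. By Lemma \ref{lem:pt}, $a$ varies by $o(1)$ on this interval and $|a|=1+o(1)$. Then Lemma \ref{lem:pt}(b) gives $\beta_1h_1\lea\ell\sqrt{h_1}\,\om$. This says $\ell^{-\iota/2}\lea1$, which is false.

If $J=J_1$, then $\ell|\dot\beta|\ge\ell\beta_1/h_1=\ell^{4\iota}\om$. By \eqref{F},
\[
M\dot J=M\dot\beta^2+\alpha\beta\ge\tfrac32M\dot\beta^2-\cF-C\ell^{1/4}\om^2.
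\]
The right side is positive by Lemma \ref{lem:energy}, since $8\iota<\vt/9$.
\end{proof}

\section{The inner region: estimates for $n$}\label{sec:wave}

We work in the rescaled variables. By Lemmas \ref{lem:pt} and \ref{lem:H2},
\begin{equation}\label{slave}
\|\nabla(|u|^2-\mu G)\|\lea\ell^\vt,\qquad\mathsf f:=\|\Delta(|u|^2-\mu G)\|\prec\ell^\vt.
\end{equation}
These errors are smaller than any power of $\ka$.

\begin{Prop}\label{prop:wave}
On $[0,T_1]$ we have $\|\nabla\ep_0\|+\|\ep_1\|\les\ka^3\sqrt L$.
\end{Prop}

\begin{proof}
Apply $\Pi$ to \eqref{resc}. Using \eqref{m2}, \eqref{N2}, Lemma \ref{lem:mod} and $\Pi De_0=0$, we obtain
\begin{align*}
\partial_s\ep_0&=\ep_1-b\Pi D\ep_0-2\ka\ka_sN_2+F_0,&\|\nabla F_0\|&\les\ka^4,\\
\partial_s\ep_1&=\Pi\Delta\sm-b\Pi(D+1)\ep_1+F_1,&\|F_1\|&\les\ka^4\sqrt L+\mathsf f.
\end{align*}
Here $F_0=\Pi\big((\ka^3\chi_\ka-b\ka^2)DN_2\big)$, and the factor $\sqrt L$ comes from $\|(D+1)(\chi_\ka DN_2)\|$. Let
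\[
\cE=\|\nabla\sm\|^2+\la A\ep_1,\ep_1\ra\sim\|\nabla\ep_0\|^2+\|\ep_1\|^2.
\]
We write $\equiv$ for equality up to $O\big(\ka^2\cE+\sqrt\cE(\ka^4\sqrt L+\mathsf f)\big)$. In $\cE_s$ the terms without a small factor cancel, and
\[
\tfrac12\cE_s\equiv-b\la\nabla\sm,\nabla AD\ep_0\ra-2\ka\ka_s\la\nabla\sm,\nabla m_2\ra-b\la A\ep_1,(D+1)\ep_1\ra.
\]
Put $Y=\la\Delta\sm,e_1\ra\la\sm,De_1\ra$. We compute the three terms.

First, $D\sm-AD\ep_0$ equals $B\ep_0$ plus a multiple of $e_1$. Its $e_0$ component is zero, and its $e_1$ component is $-\la\sm,De_1\ra$. Hence
\[
\la\nabla\sm,\nabla AD\ep_0\ra=\|\nabla\sm\|^2+\la\Pi\Delta\sm,B\ep_0\ra-Y.
\]
Second, \eqref{m2} gives $\la\nabla\sm,\nabla m_2\ra=-d_0\la\sm,De_1\ra$. By \eqref{mod3}, the second term is $\equiv2\ka Y$. Third, $\la A\ep_1,D\ep_1\ra=-\frac12\la B\ep_1,\ep_1\ra$.

The term with $\Pi\Delta\sm$ is removed by a correction. The mapping properties of $B$ and $[D,B]$ give
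\[
\partial_s\big(\ka\la\ep_1,B\ep_0\ra\big)\equiv\ka\la\Pi\Delta\sm,B\ep_0\ra+\ka\la B\ep_1,\ep_1\ra.
\]
Thus $\tilde\cE=\frac12\cE+\ka\la\ep_1,B\ep_0\ra\sim\cE$ satisfies
\[
\tilde\cE_s\equiv-\ka\Big(\la A\ep_1,\ep_1\ra-\tfrac32\la B\ep_1,\ep_1\ra\Big)-\ka\Big(\|\nabla\sm\|^2-3Y\Big).
\]
By Lemma \ref{lem:spec}, the right side is at most $-\ka\cE/10$. So for some absolute $c>0$,
\[
\partial_s\tilde\cE^{1/2}+c\ka\tilde\cE^{1/2}\les\ka^4\sqrt L+\mathsf f.
\]
Since $|\ka_s|\les\ka^3L\ll\ka^2$, the claim follows from \eqref{slave} and the initial bound.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:boot}]
Proposition \ref{prop:wave} improves the last bound in \eqref{B1}. By \eqref{mod3}, $|\partial_s\ka^{-1/2}|\le b/2$. Hence
\[
\ka^{-1/2}\le\ka(0)^{-1/2}+\tfrac12\log(\ell(0)/\ell)<|\log\ell|.
\]
Next, $\|N\|^2=1+2N_0+\|N-W^2\|^2$, and $\la H\psi,\psi\ra=\la\hat H\psi,\psi\ra+O(\beta_1)$. Conservation of energy gives
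\begin{equation}\label{orb}
\la\hat H\psi,\psi\ra+\|N-W^2\|^2+\|v\|^2\les b_0^2+\ka^4\les b_0^2.
\end{equation}
As $\ka\les\|p\|_{\dot H^{-1}}=\|v\|$, this completes \eqref{B1}.

By \eqref{gap} and \eqref{orb}, $\|\nabla(u-aP)\|\les b_0$. By Lemma \ref{lem:pt}, $|a|^2=1+O(\ka^2)$. So $\|\nabla u\|<2$. Since $\|\Delta W\|^2=3/10$, Lemma \ref{lem:H2} gives $\|\Delta u\|<2$. The remaining assertions are contained in \eqref{slave} and Lemmas \ref{lem:pt}(c) and \ref{lem:exit}.
\end{proof}

\section{Final construction: Proof of Theorem \ref{main}}\label{sec:final}

\subsection{The arc of data and the shooting argument}
We define $\mathcal C_0(\varsigma)$ for $\varsigma\in[-1,1]$, with $\ell=\ell_0$ and $\ka=b_0$. Let $k=50/h_1$. We prescribe
\[
\beta=\varsigma\beta_1/5,\qquad\dot\beta=k\beta,\qquad\alpha=Mk^2\beta
\]
in the following way. With $N^0=W^2+b_0^2\Pi(\chi(b_0^2r)N_2)$, let $N=(1+\beta)N^0/\Lambda[N^0]$. Define $p$ by \eqref{dec} with $\ep_1=0$, choosing $p_0$ so that $\la p,G\ra=\ell\dot\beta$. Finally let $\psi=a\chi(r/\ell^{0.55})P$, with the constant $a>0$ determined by \eqref{alpha}.

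These data are admissible. Indeed, $\Lambda[N^0]=1+O(b_0^4)$ by Lemma \ref{lem:P}(d), so $\|\nabla\ep_0\|\les b_0^4L$. By \eqref{m2}, $\|v\|=4b_0+O(b_0^2)$. Further,
\begin{gather*}
a^2=\mu+O(\ell^\vt),\qquad\la\hat H\psi,\psi\ra\lea\ell^{0.9},\qquad\|H\psi\|\lea\ell^{-1/3},\\
\ell|\dot\beta|\les\ell^{4\iota}\om,\qquad|\alpha|\les\ell^{\vt+7\iota},\qquad\tfrac12M\dot\beta^2-\alpha\beta\le0.
\end{gather*}
At $\varsigma=\pm1$ we have $J=2J_1$ and $\pm\beta>0$.

Choose $\epsilon_0$ so small that every arc $\mathcal C$ as in the theorem consists of admissible data, with $J>J_1$ and $\pm\beta>0$ at $\varsigma=\pm1$. By Proposition \ref{prop:boot}, each solution satisfies \eqref{B1} and \eqref{B2} up to the first time at which $J\ge J_1$. Let $\Sigma_\pm$ be the set of $\varsigma$ for which such a time exists and $\pm\beta>0$ at that time.

These sets are disjoint, and $\pm1\in\Sigma_\pm$. They are open by continuous dependence, because $\dot J>0>\dot J_1$ whenever $J=J_1$. Hence some $\varsigma$ belongs to neither. For this $\varsigma$, the bounds \eqref{B1}--\eqref{B3} hold on the maximal interval of existence $[0,T)$.

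Since $-\dot\ell\ge\frac12|\log\ell|^{-2}$, the time $T$ is finite. Moreover $\ell\to0$ as $t\to T$, for otherwise the $H^2\times H^1\times L^2$ norm would stay bounded and the solution could be continued. By \eqref{clock},
\begin{equation}\label{Rk}
R:=\frac{T-t}\ell=\frac{1+O(\bar\ka^{1/2})}\ka,\qquad\bar\ka(t)=\sup_{t'\ge t}\ka(t').
\end{equation}
Thus Section \ref{sec:schr} applies on all of $[0,T)$, with $T_0=T$. We put $\lambda=1/\ell$ and $a=|a|e^{i\theta}$. By \eqref{orb} and the bounds following it, the remainder in the theorem has norm $O(b_0)$, which is less than $\delta_0$ for small $b_0$.

\subsection{The blow up rate}
Let $\cH=\frac12\int_{r<T-t}(n^2+|v|^2)$, and let $\mathsf v$ be the radial component of the rescaled velocity. Then $\mathsf v=-r^{-3}\int_0^rp\,\tilde r^3d\tilde r$. By Proposition \ref{prop:wave}, $\|q\|\les\ka^3\sqrt L$. Hence
\[
\mathsf v=\ka\mathsf v_1+O(\ka^3\sqrt L/r),\qquad\mathsf v_1=-r^{-3}\int_0^rDW^2\,\tilde r^3d\tilde r=128r^{-3}\log r+O(r^{-3})\quad(r\to\infty).
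\]
By \eqref{m2}, $\|\mathsf v_1\|^2=16$. Together with \eqref{dec}, \eqref{N2} and $N_0=O(\ka^4)$, this gives
\begin{equation}\label{H}
\cH=\tfrac12+8\ka^2+O(\ka^3L).
\end{equation}
On the light cone we use $|\ep_0(R)|\les\ka^3\sqrt L/R$, and find
\[
(N+\mathsf v)(R)=-64\ka^2R^{-2}\log R+128\ka R^{-3}\log R+O(\ka^4\sqrt L).
\]
The local energy identity for the wave equation reads
\[
\cH_s=-\tfrac3{32}R^3(N+\mathsf v)^2(R)+\int_{r<R}\mathsf v\,\partial_r|u|^2.
\]
By \eqref{slave} we may replace $|u|^2$ by $\mu G$ in the last term. Now $\int\mathsf v\,G_r=\beta_s$ is negligible. For $r>R$ we have $|\mathsf v|\les\ka^3L/r$, so
\[
\int_{r>R}|\mathsf v\,G_r|\les\ka^3L\,\|P\|_{\dot H^1(r>R)}^2\les\ka^5L.
\]
With \eqref{Rk} we arrive at
\[
\cH_s=-384\,\ka^5L^2\big(1+O(\bar\ka^{1/2}+L^{-1/2})\big).
\]
Let $x=(\cH-\frac12)/8$ and $\tau=|\log(T-t)|$, so that $\tau_s=1/R$. By \eqref{H},
\[
\frac{dx}{d\tau}=-12x^2\log^2x\,\big(1+O(\bar\ka^{1/2}+L^{-1/2})\big).
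\]
The error is small from the start, so $x\to0$. Then $\ka\to0$, and the error is $o(1)$. It follows that $\frac d{d\tau}(x\log^2x)^{-1}\to12$, whence
\[
\ka^2=\frac{1+o(1)}{12\tau\log^2\tau}.
\]
Since $\lambda=R/(T-t)$, this and \eqref{Rk} prove \eqref{rate}.

\subsection{The radiation}
\emph{The Schr\"odinger part.} Let $\mathcal U(t,t')$ be the propagator of $\cL_V$, which is unitary on $L^2$. Let $z_0$ be an $H^2$ solution of $\cL_Vz_0=0$. Then $\zeta_0=(\Delta+V)z_0$ solves $\cL_V\zeta_0=i\dot Vz_0$. The proof of \eqref{Vdot} and elliptic regularity on $r>1$ give
\[
\|\dot Vz_0\|_{L^{4/3}}\lea\gamma\rho(\|\zeta_0\|+\|z_0\|).
\]
The coefficient is $\lea\ell^{\eta-1/2}$, and so has small norm in $L^2(0,T)$. By the Strichartz estimate, $\mathcal U$ is uniformly bounded between the graph norms of $\Delta+V$. Since $\|V\|\les\delta$, the form norms of these operators are uniformly equivalent to the $H^1$ norm. By interpolation, $\mathcal U$ is uniformly bounded on $H^1$.

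The graph norm controls the $H^{3/2}$ norm, because $\|Vz_0\|_{L^{8/5}}\les\delta\|z_0\|_{L^8}$. So $z_0$ is bounded in $H^{3/2}$ and Lipschitz in $L^2$, and it converges in $H^1$ as $t\to T$.

Now $\|\tilde w\|_{H^1}\lea\om/\ell$ is integrable in time. Hence $z(t)-\mathcal U(t,t')z(t')\to0$ in $H^1$ as $t'\to T$, uniformly in $t>t'$. Consequently $z(t)$ has a limit $\psi^*$ in $H^1$. In the identity
\[
\psi=aP+w^\perp-\chi_1z+z,
\]
the two middle terms tend to zero in $\dot H^1$. Also $|a|\to1$ and $\|P-W_\lambda\|_{\dot H^1}\les\ka^2\to0$. So $\psi-e^{i\theta}W_\lambda\to\psi^*$ in $\dot H^1$.

\emph{The wave part.} Fix a small $r_0>0$. By Lemma \ref{lem:mod}, $\|(\dot n,\dot v)\|_{L^2(r>r_0)}\lea1/r_0$, which is integrable in time. So $(n,v)$ converges in $L^2(r>r_0)$ to a limit $(n^*,v^*)\in L^2(\R^4)$ independent of $r_0$.

For $t\ge T-r_0$ consider $\cH_0=\frac12\int_{r<T-t+r_0}(n^2+|v|^2)$. As in \eqref{H}, $\cH_0(T-r_0)\to\frac12$ when $r_0\to0$. The local energy identity and \eqref{slave} give
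\[
\dot\cH_0\les\ell^{\vt/2-1}+|\dot\beta|+\|\nabla G\|_{L^2(r>r_0)}\les\ell^{\vt/2-1}+\ka^2/r_0.
\]
The integral of the right side over $[T-r_0,T)$ tends to zero with $r_0$. Since $\la n,W_\lambda^2\ra=1+N_0\to1$, we obtain
\[
\lim_{r_0\to0}\limsup_{t\to T}\|(n-W_\lambda^2,v)\|_{L^2(r<r_0)}=0.
\]
Hence $(n-W_\lambda^2,v)\to(n^*,v^*)$ in $L^2$.

Finally, mollifying and truncating $\mathcal C_0$ produces continuous arcs of $C_c^\infty$ data arbitrarily close to $\mathcal C_0$ in $\cX$. This completes the proof of Theorem \ref{main}.\qed

\begin{thebibliography}{BGHN}

\bibitem[BGHN]{BGHN} I. Bejenaru, Z. Guo, S. Herr, K. Nakanishi, \emph{Well-posedness and scattering for the Zakharov system in four dimensions}, Anal. PDE 8 (2015), 2029--2055.

\bibitem[BE]{BE} G. Bianchi, H. Egnell, \emph{A note on the Sobolev inequality}, J. Funct. Anal. 100 (1991), 18--24.

\bibitem[Br]{Br} Y. Brenier, \emph{Convergence of the Vlasov--Poisson system to the incompressible Euler equations}, Comm. Partial Differential Equations 25 (2000), 737--754.

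\bibitem[CHN1]{CHN1} T. Candy, S. Herr, K. Nakanishi, \emph{The Zakharov system in dimension $d\ge4$}, J. Eur. Math. Soc. 25 (2023), 3177--3228.

\bibitem[CHN2]{CHN2} T. Candy, S. Herr, K. Nakanishi, \emph{Global wellposedness for the energy-critical Zakharov system below the ground state}, Adv. Math. 384 (2021), 107746.

\bibitem[CN]{CN} T. Candy, K. Nakanishi, \emph{Scattering for the 4D Zakharov system below the ground state}, arXiv:2606.19634.

\bibitem[GLM]{GLM} T.-E. Ghoul, J. Liu, N. Masmoudi, \emph{Asymptotic stability of self-similar blow-up for the two-dimensional Zakharov system}, arXiv:2611.16731.

\bibitem[GTV]{GTV} J. Ginibre, Y. Tsutsumi, G. Velo, \emph{On the Cauchy problem for the Zakharov system}, J. Funct. Anal. 151 (1997), 384--436.

\bibitem[GV]{GV} J. Ginibre, G. Velo, \emph{On a class of nonlinear Schr\"odinger equations. II. Scattering theory, general case}, J. Funct. Anal. 32 (1979), 33--71.

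\bibitem[GM]{GM} L. Glangetas, F. Merle, \emph{Existence of self-similar blow-up solutions for Zakharov equation in dimension two. I}, Comm. Math. Phys. 160 (1994), 173--215.

\bibitem[GN]{GN} Z. Guo, K. Nakanishi, \emph{The Zakharov system in 4D radial energy space below the ground state}, Amer. J. Math. 143 (2021), 1527--1600.

\bibitem[HR]{HR} M. Hillairet, P. Rapha\"el, \emph{Smooth type II blow-up solutions to the four-dimensional energy-critical wave equation}, Anal. PDE 5 (2012), 777--829.

\bibitem[KT]{KT} M. Keel, T. Tao, \emph{Endpoint Strichartz estimates}, Amer. J. Math. 120 (1998), 955--980.

\bibitem[Ki]{Kim} T. Kim, \emph{Smooth radial quantized Type II blow-up for the three-dimensional energy-critical nonlinear Schr\"odinger equation}, arXiv:2610.26127.

\bibitem[KST]{KST} J. Krieger, W. Schlag, D. Tataru, \emph{Renormalization and blow up for charge one equivariant critical wave maps}, Invent. Math. 171 (2008), 543--615.

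\bibitem[KS1]{KS1} J. Krieger, T. Schmid, \emph{Finite time blow up for the energy critical Zakharov system I: approximate solutions}, arXiv:2407.19971.

\bibitem[KS2]{KS2} J. Krieger, T. Schmid, \emph{Finite time blow up for the energy critical Zakharov system II: exact solutions}, arXiv:2407.19972.

\bibitem[Li]{Liu} J. Liu, \emph{Finite-time blow-up for radial negative-energy solutions of the Zakharov system in two and three dimensions}, arXiv:2611.38976.

\bibitem[Pe]{Per} G. Perelman, \emph{Blow up dynamics for equivariant critical Schr\"odinger maps}, Comm. Math. Phys. 330 (2014), 69--105.

\bibitem[RR]{RR} P. Rapha\"el, I. Rodnianski, \emph{Stable blow up dynamics for the critical co-rotational wave maps and equivariant Yang--Mills problems}, Publ. Math. Inst. Hautes \'Etudes Sci. 115 (2012), 1--122.

\bibitem[RS]{RS} I. Rodnianski, J. Sterbenz, \emph{On the formation of singularities in the critical $O(3)$ $\sigma$-model}, Ann. of Math. 172 (2010), 187--242.

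\bibitem[Yi]{Yin} Y. Yin, \emph{Smooth asymptotically self-similar blow up for the scalar Zakharov system in dimension $3$}, arXiv:2611.12052.

\bibitem[Za]{Z} V. E. Zakharov, \emph{Collapse of Langmuir waves}, Sov. Phys. JETP 35 (1972), 908--914.

\end{thebibliography}

\end{document}
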